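# Positive scalar curvature and symplectic forms on $\mathbb{CP}^2$ and other simply connected 4-manifolds

Claude

*Autonomous unpublished manuscript*

## I. Introduction

Let $\mathcal R_+(X)$ be the space of metrics of positive scalar curvature on a closed manifold $X$. In dimension three it is empty or contractible [BK]. On high dimensional spin manifolds index theory finds homotopy in infinitely many degrees [BERW]. In dimension four, Ruberman [Ru] and Auckly and Ruberman [AR] found nontrivial homotopy groups for large connected sums, and Kang, Park and Taniguchi [KPT] recently treated the sphere. They show that $\mathcal R_+(S^4)$ is disconnected and that the component of the round metric has infinitely many nonzero homotopy groups.

The next two manifolds are $\mathbb{CP}^2$ and $S^2\times S^2$. The first is not spin, the second has $b^+>0$, and [KPT] leaves both aside. To our knowledge it was open whether $\mathcal R_+(X)$ is contractible for either of them, or for any $\#^m\mathbb{CP}^2$ with $m\geq 1$.

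We use the degree of the real Seiberg–Witten map, which Miyazawa [Mi] attaches to an involution. It equals $1$ if the involution preserves a metric of positive scalar curvature. Suppose instead that we only have an $N$-sphere of such metrics, on which the involution acts antipodally. We show that the degree is then congruent to $\pm1$ modulo a power of $2$ which grows with $N$. No spin structure is needed for this. The case $N=1$ on homology spheres is in [KPT], and so is the involution from which we start. The outcome is:

**Theorem.** *Let $X$ be a connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$ which is spin or has nonzero signature. Put $k=\min(b^+,b^-)$.*

1. *There is a component of $\mathcal R_+(X)$ with infinitely many nonzero homotopy groups. For every $n\ge1$ it has $\pi_i\ne0$ for some $i$ with $n\le i\le 2n+2k+6$.*
2. *If $X=\#^m\mathbb{CP}^2$ or $X=S^2\times S^2$, then $\mathcal R_+(X)$ is not simply connected.*

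Here "not simply connected" means that $\pi_0$ or $\pi_1$ is nontrivial. The proof applies to other spaces of metrics as well, for example to the metrics of positive Ricci or positive sectional curvature on $\mathbb{CP}^2$. It also bears on the problem of describing the space of cohomologous symplectic forms (cf. [MS, ch. 14]).

**Corollary.** *Let $(X,\omega)$ be $\mathbb{CP}^2$ with the Fubini–Study form, or $S^2\times S^2$ with round factors of equal area. The space of symplectic forms in the class $[\omega]$ is not simply connected, and the component of $\omega$ has infinitely many nonzero homotopy groups. Moreover,*
$$\pi_0\operatorname{Diff}(\mathbb{CP}^2)\ne\mathbb Z/2\quad\text{or}\quad \pi_1PU(3)\to\pi_1\operatorname{Diff}(\mathbb{CP}^2)\ \text{ is not onto.}$$

For rational information on diffeomorphism groups in dimension four, obtained from configuration space integrals, see [Wa] and [LX].

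We cannot decide which of the two alternatives holds. So the question in [KPT], whether $\mathbb{CP}^2$ or $S^2\times S^2$ has an exotic diffeomorphism, stays open. The manifolds $\#^k(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$, $k\ge1$, are not covered by the method.

Chapter II recalls the degree and gives a finite dimensional model for the monopole map over a ball of metrics. The congruences are proved in chapter III. Chapter IV constructs the involutions, and the last chapter draws the conclusions about homotopy groups.

## II. The degree of an involution

### II.a Real monopoles

Let $X$ be a closed, oriented, simply connected 4-manifold. Let $\iota$ be an orientation preserving involution whose fixed set is a nonempty union of surfaces, and let $g_0$ be an invariant metric.

A *Real structure* on a $\operatorname{Spin}^c$-structure $\mathfrak s$ is an antilinear isometric lift $I$ of $\iota$ to the spinor bundles $W^\pm$ which is compatible with Clifford multiplication and satisfies $I^2=1$. Any other Real structure has the form $w^2I=wIw^{-1}$ for an invariant function $w:X\to U(1)$, so $I$ is unique up to isomorphism. On imaginary forms we let $I$ act by $-\iota^*$.

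**2.1 Definition.** The pair $(\iota,\mathfrak s)$ is *admissible* if $\mathfrak s$ has a Real structure, $c_1(\mathfrak s)^2=\operatorname{Sign}(X)$, and $\iota^*$ is the identity on self dual harmonic forms.

Put $k=b^+(X)$, and write $\sigma$ for the sign representation of $C=\{1,I\}$. For an admissible pair the Dirac operator has index $0$, and the space $H^+$ of imaginary self dual harmonic forms is $k\sigma$.

We speak of *the spin case* if $\mathfrak s$ is a spin structure. Since the fixed set has codimension two, $\iota$ then has a spin lift $\tilde\iota$ with $\tilde\iota^2=-1$. It commutes with $\operatorname{Pin}(2)=U(1)\cup jU(1)$, and we take $I=j\tilde\iota$. On forms $j$ acts by $-1$ and $\tilde\iota$ by $\iota^*$. Let $G$ be the group generated by $U(1)$ and $I$, together with $j$ in the spin case.

Choose an $I$-invariant connection $A_0$ on $\det W^+$ with harmonic curvature. In the spin case take the product connection. With $\kappa=\frac12F_{A_0}^+$ and the usual quadratic term $q$, the monopole map is
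$$\mu(\phi,a)=\bigl(D_{A_0}\phi+a\cdot\phi,\ \ d^+a+\kappa-q(\phi),\ \ d^*a\bigr). \tag{$*$}$$
It maps $L^2_5(W^+\oplus i\Lambda^1)$ to $L^2_4(W^-\oplus i\Lambda^+\oplus i\Lambda^0)$, where functions are taken modulo constants. The map is $G$-equivariant. It is the sum of a linear Fredholm operator and a compact map, and its zero set is bounded, uniformly over compact families of metrics [BF].

For an admissible pair, the restriction of $\mu$ to the $I$-invariant subspaces has index $0$. The absolute value of its Leray–Schauder degree on a large ball is Miyazawa's invariant $d(\iota)=d(\iota,\mathfrak s)$. It does not depend on the invariant metric. We quote two facts about it.

**2.2 Theorem.**

(a) ([Mi], [Ba]; this is the Real version of [B].) *The degree $d$ is multiplicative under equivariant connected sums of admissible pairs, formed at points of the fixed surfaces.*

(b) ([KPT].) *The standard $S^4$ carries an involution $\tau$ with fixed set a 2-sphere and $d(\tau)=3$.*

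The involution in (b) is the deck transformation of the double cover branched along a Cappell–Shaneson knot.

### II.b Spheres of metrics

**2.3 Definition.** The involution $\iota$ is *$N$-positive* if there is a continuous map $S^N\to\mathcal R_+(X)$, $x\mapsto g_x$, with $g_{-x}=\iota^*g_x$.

Let $D\subset\mathbb R^{N+1}$ be the unit ball. The group $G$ acts on $D$: the element $I$ acts by $-1$, while $U(1)$ and $j$ act trivially.

**2.4 Proposition.** *Let $(\iota,\mathfrak s)$ be admissible and $N$-positive. Then there are a finite dimensional representation $V=E\oplus U$ of $G$, a closed ball $B\subset V$ about the origin, and a continuous $G$-map*
$$F:D\times B\longrightarrow V\oplus H^+$$
*without zeroes on $D\times\partial B$. The circle $U(1)$ acts by scalars on $E$ and trivially on $U$, and the following hold.*

(i) *$F(x,0,a)=(0,a,\kappa(x))$ for a map $\kappa:D\to H^+$. In the spin case $\kappa=0$.*

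(ii) *The map $F(0,\cdot):B^I\to V^I$ has degree $\pm d(\iota)$.*

(iii) *For $x\in\partial D$ one has $F(x,\phi,a)=(L(x)\phi,a,\kappa(x))$. The map $L(x)$ is complex linear, and quaternionic linear in the spin case. It is invertible whenever $\kappa(x)=0$.*

*Proof.* Extend the family of metrics to $D$ by $g_{tx}=(1-t)g_0+tg_x$. The positive self adjoint isometry from $(TX,g_x)$ to $(TX,g_0)$ identifies the spinors and the self dual forms of the two metrics. This identification is natural, hence equivariant.

Let $A_x$ be the unique connection with $g_x$-harmonic curvature such that $A_x-A_0$ is $g_x$-coclosed. Write $D_x$ for its Dirac operator and put $\kappa(x)=\frac12F^+_{A_x}$. Formula $(*)$ now gives an equivariant family $\mu_x$, $x\in D$.

For $x\in\partial D$ we deform $\mu_x$ in two steps. First replace $q$ by $tq$, with $t$ going from $1$ to $0$. At a zero of the deformed map the Weitzenböck formula reads
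$$0=\int_X|\nabla\phi|^2+\tfrac14\operatorname{scal}(g_x)|\phi|^2+ct|\phi|^4$$
with a constant $c>0$. Thus $\phi=0$. Harmonic forms are orthogonal to the image of $d^+$, so $\kappa(x)=0$ and then $a=0$.

Next replace $a\cdot\phi$ by $ta\cdot\phi$, again with $t$ going from $1$ to $0$. At a zero, the last two components give $\kappa(x)=0$ and $a=0$. The Weitzenböck formula then gives $\phi=0$. It also shows that $D_x$ is injective if $x\in\partial D$ and $\kappa(x)=0$.

Attach these homotopies as a collar to $\partial D$ and identify the enlarged ball radially with $D$. We obtain a family, still called $\mu_x$, which has bounded zero set and is affine over $\partial D$.

Put $\mathcal U=L^2_5(i\Lambda^1)$. The operator $(d^+,d^*)$ is injective on $\mathcal U$, and its cokernel is the space of self dual harmonic forms. These cokernels form a $G$-bundle over $D$. It is isomorphic to $D\times H^+$, because $D$ is equivariantly contractible. We may therefore take $L^2_4(W^-)\oplus\mathcal U\oplus H^+$ as the target, and then
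$$\mu_x(\phi,a)=(D_x\phi,a,\kappa(x))+c_x(\phi,a).$$
Here $c$ is compact, $c_x(0,a)=0$, and $c_x=0$ for $x\in\partial D$.

Choose a ball containing all zeroes in its interior. On its boundary sphere $\|\mu_x\|\ge\epsilon$ for some $\epsilon>0$, since the family is proper on closed bounded sets. Choose finite dimensional invariant subspaces $E\subset L^2_4(W^-)$ and $U\subset\mathcal U$ so large that

- $E+\operatorname{im}D_x=L^2_4(W^-)$ for all $x$, and
- the orthogonal projection $p$ onto $E\oplus U\oplus H^+$ satisfies $\|(1-p)c_x\|<\epsilon$ on the ball.

The spaces $E_x=D_x^{-1}(E)$ form a $G$-bundle over $D$, of the same rank as $E$. A representation of this kind is determined by its dimension. Indeed, it is a complex vector space with a conjugation or, in the spin case, a module over $\mathbb H\otimes\mathbb C=M_2(\mathbb C)$. So this bundle is isometrically isomorphic to $D\times E$.

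Let $F(x,\cdot)$ be the restriction of $p\mu_x$ to the ball in $E_x\oplus U$, and put $L(x)=D_x|_{E_x}$. Properties (i) and (iii) hold by construction. Property (ii) is the definition of the Leray–Schauder degree. ∎

## III. Congruences

Throughout this chapter $(\iota,\mathfrak s)$ is admissible, $d=d(\iota)$, and $F$ is the map of (2.4).

### III.a Spheres of large dimension

We use the $K$-theoretic degree, as in [Fu], but compare it with its restriction to $\partial D$.

**3.1 Proposition.** *If $\iota$ is $(2s-1)$-positive, then $2^s$ divides $2^k(d^2-1)$.*

*Proof.* Keep only the action of $C$ and put $W=V\oplus k\sigma$. Identify $V\oplus V$ and $W\oplus W$ with the complexifications $V_{\mathbb C}$ and $W_{\mathbb C}$ of these real representations. Consider
$$\tilde F(x,v,v')=\bigl(F(x,v),F(x,v')\bigr).$$
This map has no zeroes on $D\times\partial(B\times B)$. Writing $\lambda$ for Thom classes in equivariant complex $K$-theory, we have
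$$\tilde F^*\lambda_{W_{\mathbb C}}=\beta\cdot\lambda_{V_{\mathbb C}},\qquad \beta\in K_C(D)=R(C)=\mathbb Z[\sigma]/(\sigma^2-1).$$

Restrict this equation to the fixed set and take the trace of $I$. The map on fixed sets has degree $d^2$. Each complex summand $\sigma$ contributes a factor $2$, and $W_{\mathbb C}$ has $k$ more of them than $V_{\mathbb C}$. Hence
$$\beta(I)=2^kd^2 .$$

Over $\partial D$ the map is $\tilde F(x,w)=(M(x)w,\tilde\kappa(x))$. Here $\tilde\kappa=(\kappa,\kappa)$, and $M(x)$ is the complexification of the real linear map $L(x)\oplus\mathrm{id}_U$. Choose $\delta>0$ such that $L$ is invertible on
$$P=\{x\in\partial D:\ |\kappa(x)|\le\delta\},$$
and let $P'\subset P$ be the set where $|\kappa|=\delta$.

There are no zeroes where $|\kappa|\ge\delta$. So the restriction of $\tilde F^*\lambda_{W_{\mathbb C}}$ over $\partial D$ comes by excision from the pair
$$(P,P')\times(B\times B,\partial(B\times B)).$$
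On this pair it is the product of $\tilde\kappa^*\lambda_{k\sigma_{\mathbb C}}$ and $M^*\lambda_{V_{\mathbb C}}$. The second factor equals $\lambda_{V_{\mathbb C}}$, since over $P$ the map $M$ is an automorphism of a complex $C$-bundle. The image of the first factor in $K_C(\partial D)$ is the Euler class $(1-\sigma)^k$.

Thus $\beta-(1-\sigma)^k$ vanishes in $K_C(\partial D)$. Now $\partial D$ is the unit sphere of $s\sigma_{\mathbb C}$, so the kernel of $R(C)\to K_C(\partial D)$ is generated by $(1-\sigma)^s$. Taking the trace of $I$ gives the claim. ∎

### III.b The 2-sphere

Doubling the map loses information, which we recover in two cases. Suppose $\iota$ is $2$-positive, and suppose that $k=0$ or that we are in the spin case. Then $\kappa=0$, so $L$ is invertible on all of $\partial D=S^2$. It satisfies $L(-x)=IL(x)I$.

**3.2 Lemma.** *The map $L$ extends to a family of automorphisms of $E$ over $D$ with $L(-x)=IL(x)I$. They are complex linear, and quaternionic linear in the spin case.*

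*Proof.* The ball $D$ arises from $S^2\cup\{0\}$ by attaching pairs of cells of dimensions $1$, $2$ and $3$, and $I$ interchanges the two cells of each pair. An equivariant map from $S^2$ to a $2$-connected group with involution therefore extends, with value $1$ at the origin. This settles the spin case, as $GL_n(\mathbb H)$ is $2$-connected.

In the other case write $E=\mathbb C^n$, with $I$ acting by conjugation. Since $S^2$ is simply connected, $\det L=e^f$ for a continuous function $f$. It satisfies $f(-x)=\overline{f(x)}+2\pi i l$ for a fixed integer $l$. The formula
$$f(tx)=tf(x)+(1-t)\pi i l$$
extends $f$ to $D$ and preserves this relation. So $\operatorname{diag}(e^f,1,\dots,1)$ is an equivariant invertible family over $D$. After dividing by it, $L$ takes values in the $2$-connected group $SL_n(\mathbb C)$. ∎

The next lemma is a special case of results of Bredon [Br] and Landweber [La]. We include the short argument.

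**3.3 Lemma.** *The degree of a stable $C$-map $S^{3\sigma}\to S^0$ on fixed sets is divisible by $8$.*

*Proof.* Call this degree $e$. The Hopf map, with complex conjugation acting, is a stable $C$-map $S^\sigma\to S^0$ of degree $\pm2$ on fixed sets. Smashing with it gives a map $h:S^{4\sigma}\to S^0$ of degree $\pm2e$ on fixed sets.

The representation $4\sigma$ is spin. By the Thom isomorphism in $KO_C$, the class $h^*(1)$ is the product of the Thom class and an element of $KO_C^{-4}(pt)$. Such an element is a virtual quaternionic representation, so its image in $R(C)$ has the form $2a+2b\sigma$.

Nonequivariantly $h$ has finite order, whence $a+b=0$. The restriction of the complexified Thom class to the fixed set is $\pm(2-2\sigma)$. Taking the trace of $I$ gives $2e=\pm16a$. ∎

**3.4 Proposition.** *If $k=0$ and $\iota$ is $2$-positive, then $d\equiv\pm1 \pmod 8$.*

*Proof.* Extend $L$ by (3.2) and compose $F$ with $L^{-1}\oplus\mathrm{id}_U$. This changes the degree in (2.4.ii) at most by a sign. We obtain a $C$-map $D_+\wedge S^V\to S^V$ which is the projection over $\partial D$.

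Extend it by the projection to $S^{3\sigma}=\mathbb R^3\cup\{\infty\}$, and subtract the projection in the stable category. The difference vanishes over $\infty$, so it comes from a stable $C$-map $S^{3\sigma}\to S^0$. Its degree on fixed sets is $\pm d-1$. Now apply (3.3). ∎

**3.5 Proposition.** *In the spin case with $k=1$, if $\iota$ is $2$-positive, then $d\equiv\pm1\pmod 8$.*

*Proof.* Extend $L$ by (3.2). Using a cut-off function of $|\phi|$, interpolate linearly between $F$ and the map $(L(x)\phi,a,0)$, so that the two agree near $\phi=0$. If the cut-off has small enough support, no zeroes on $D\times\partial B$ appear, by (2.4.i). Nothing changes over $\partial D$.

The zero set is now the disjoint union of $D\times\{0\}$ and a compact subset of
$$\Omega=\{(x,\phi,a)\in\operatorname{int}(D\times B):\ \phi\ne0\}.$$
The origin contributes $\pm1$ to the degree in (2.4.ii). We have to show that the contribution of $\Omega^I$ is divisible by $8$.

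The group $\operatorname{Pin}(2)$ acts freely on $\Omega$. So $F$ defines a section of a vector bundle over $Q=\Omega/\operatorname{Pin}(2)$, and the rank of this bundle is $\dim Q-1$. The section is equivariant for the involution given by $G/\operatorname{Pin}(2)$.

We determine the fixed set in $Q$. If $p\tilde\iota$, with $p\in\operatorname{Pin}(2)$, fixes a point of $\Omega$, then so does its square $-p^2$. Hence $p^2=-1$, which means $p=\pm i$ or $p\in jU(1)$. These elements $p\tilde\iota$ are conjugate to $i\tilde\iota$ and to $I$, respectively. The fixed set is therefore
$$Q_1\sqcup Q_2,\qquad Q_1=\Omega^{i\tilde\iota}/U(1),\quad Q_2=\Omega^I/\{\pm1,\pm j\}.$$

Over the fixed set the section takes values in the invariant subbundle. On $Q_1$ the rank of this subbundle exceeds $\dim Q_1$. On $Q_2$ it equals $\dim Q_2$, because $I$ acts by $-1$ on $H^+$.

We now make small equivariant perturbations supported near the zero set. First make the section smooth there, with no zeroes on $Q_1$ and with finitely many transverse zeroes on $Q_2$. Let $z$ be their number. At each of them the derivative normal to $Q_2$ is a linear map between $(-1)$-eigenspaces, and the source has dimension one more than the target. We may make this map surjective. Away from the fixed set the action is free, and ordinary transversality applies.

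The zero set has become a closed $1$-manifold carrying an involution with exactly $z$ fixed points. Hence $z$ is even.

Each of these points lifts to four zeroes in $\Omega^I$. The four have the same local degree, since $\{\pm1,\pm j\}$ acts in the same way on the source $V^I$ and on the target $V^I$. So $\Omega^I$ contributes four times a sum of $z$ signs, which is a multiple of $8$. ∎

**Remark.** For $k=0$ and $N=1$ the same count gives the obstruction found in [KPT].

## IV. The involutions

### IV.a Standard involutions

Recall that $(S^2\times S^2)\#\overline{\mathbb{CP}}{}^2\cong\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$. So each manifold in the Theorem can be oriented in such a way that
$$X=\#^k(S^2\times S^2)\ \#\ \#^m\overline{\mathbb{CP}}{}^2 .$$
From now on $X$ has this form.

**4.1 Lemma.** *There is an admissible pair $(\iota_0,\mathfrak s)$ on $X$ such that $\iota_0$ preserves a metric of positive scalar curvature and $d(\iota_0)=1$. If $m=0$, then $\mathfrak s$ is the spin structure.*

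*Proof.* On $S^2\times S^2$ rotate the first factor by $\pi$ and take the spin structure. The action on cohomology is trivial, so the pair is admissible. If $X=S^4$, use a rotation fixing a 2-sphere.

On $\mathbb{CP}^2$ take complex conjugation. It lifts to an antilinear involution of the spinor bundle $\Lambda^{0,*}\otimes\mathcal O(-1)$, whose determinant line has degree $1$. After reversing the orientation we have $c_1^2=-1=\operatorname{Sign}$ and $b^+=0$.

These involutions preserve the standard metrics. Form the equivariant connected sum at fixed points. The connected sum construction of [GL] can be carried out invariantly under the isometries fixing the chosen points. It therefore gives an invariant metric of positive scalar curvature.

For this metric $\kappa$ lies in $(H^+)^I=0$. By the Weitzenböck formula the origin is the only zero of $(*)$, and the Dirac operator is injective, hence invertible. So the origin is a nondegenerate zero of the $I$-invariant part, and $d(\iota_0)=1$. ∎

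### IV.b Changing the involution in a ball

Let $r=\operatorname{diag}(1,1,-1,-1)$. Linearize the involution $\tau$ of (2.2.b) at a fixed point and move this point to $\infty$. By the disc theorem we may then regard $\tau$ as an involution of $\mathbb R^4$ which equals $r$ outside the unit ball. Let $\mathcal H$ be the group of diffeomorphisms of $\mathbb R^4$ which are the identity outside the unit ball.

Fix two disjoint round balls inside the unit ball, with centres on the fixed plane of $r$. Identify each with the unit ball by a dilation and a translation. These identifications commute with $r$.

Suppose the diffeomorphisms $f$ and $f'$ are both the identity, or both $r$, outside the unit ball. Define $f*f'$ to be $f$ on the first small ball, $f'$ on the second, and the identity, respectively $r$, elsewhere. Then
$$(f*f')(h*h')=(fh)*(f'h'),\qquad r*r=r .$$
Put $\tau_1=\tau$ and $\tau_{2l}=\tau_l*\tau_l$.

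Choose an oriented chart of $X$ in which $\iota_0=r$, and use it to regard $\mathcal H$ as a subgroup of $\operatorname{Diff}^+(X)$. For $l$ a power of $2$, let $\iota_l$ be the involution obtained by replacing $r$ with $\tau_l$ in this chart. It is the equivariant connected sum of $\iota_0$ with $l$ copies of $\tau$. So it is admissible, and (2.2) and (4.1) give
$$d(\iota_l)=3^l. \tag{$**$}$$

Although the degree grows, the involutions $\iota_{2^n}$ agree with $\iota_0$ over larger and larger spheres, in the following sense.

**4.2 Lemma.** *For each $n\ge0$ there is a continuous map $u:S^n\to\mathcal H$ with*
$$u(-x)=\tau_{2^n}\,u(x)\,r .$$

*Proof.* For $n=0$ put $u(1)=\mathrm{id}$ and $u(-1)=\tau r$. Given $u$ on $S^n$, let $\rho$ be a hyperplane reflection of $S^n$ and set
$$w(x)=u(x)*u(\rho x).$$
Since $\rho$ commutes with the antipodal map, $w(-x)=\tau_{2^{n+1}}w(x)r$. We claim that $w$ is homotopic to a constant map.

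Expanding either small ball to the unit ball shows that $h\mapsto h*\mathrm{id}$ and $h\mapsto\mathrm{id}*h$ are homotopic to the identity of $\mathcal H$. So $*$ is homotopic to the group multiplication. For $n=0$ the claim follows, since $u(1)u(-1)=u(-1)u(1)$.

For $n\geq1$ take a base point $x_0$ fixed by $\rho$, and write $u=u_0v$ with $u_0=u(x_0)$. Then
$$w=(u_0*u_0)\,\bigl(v*(v\circ\rho)\bigr).$$
The second factor represents $[v]-[v]=0$ in $\pi_n(\mathcal H,\mathrm{id})$. This proves the claim.

Extend $w$ over the upper hemisphere of $S^{n+1}$. The required relation then defines it on the lower hemisphere. This is consistent because $h\mapsto\tau_{2^{n+1}}hr$ is an involution of $\mathcal H$. ∎

## V. Homotopy groups

We now combine the congruences with these involutions. The Theorem of the introduction is the case $Y=\mathcal R_+(X)$ of the following statement, with $y$ the metric of (4.1).

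**5.1 Theorem.** *Let $X=\#^k(S^2\times S^2)\,\#\,\#^m\overline{\mathbb{CP}}{}^2$. Let $Y$ be a nonempty space with a continuous action of $\operatorname{Diff}^+(X)$ and a continuous equivariant map $Y\to\mathcal R_+(X)$.*

1. *If $y\in Y$ is fixed by $\iota_0$, then for every $n\ge1$ there is an $i$ with $n\le i\le2n+2k+6$ and $\pi_i(Y,y)\ne0$.*
2. *If $k=0$, or if $X=S^2\times S^2$, then $Y$ is not simply connected.*

*Proof.* An equivariant map from the antipodal sphere $S^i$ to a space with involution extends equivariantly to $S^{i+1}$ as soon as it is homotopic to a constant. We use this in both parts.

(1) Put $\iota=\iota_{2^n}$ and take $u$ from (4.2). The map $x\mapsto u(x)y$ from $S^n$ to $Y$ is equivariant for $\iota$, since
$$u(-x)\,y=\iota\,u(x)\,\iota_0\,y=\iota\,u(x)\,y .$$
Its image lies in one path component. This component is a translate of the component of $y$, and so has the same homotopy groups.

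Suppose these groups vanish for $n\le i\le 2n+2k+6$. Then the map extends equivariantly to $S^{2s-1}$, where $s=n+k+4$. Thus $\iota$ is $(2s-1)$-positive. By (3.1) and $(**)$,
$$2^{n+4}\ \text{ divides }\ 9^{2^n}-1 .$$
But
$$9^{2^n}-1=8\prod_{t=0}^{n-1}\bigl(9^{2^t}+1\bigr),$$
and each factor of the product is congruent to $2$ modulo $4$. So the exact power of $2$ dividing this number is $2^{n+3}$, a contradiction.

(2) If $Y$ were simply connected, there would be a map $S^2\to Y$ equivariant for $\iota_1$. Then $\iota_1$ would be $2$-positive. Since $d(\iota_1)=3$, this contradicts (3.4) if $k=0$, and (3.5) if $X=S^2\times S^2$. ∎

**Remark.** On $\mathbb{CP}^2$ and $S^2\times S^2$ the involution $\iota_0$ preserves the standard metric. Both conclusions therefore hold for every diffeomorphism invariant subspace of $\mathcal R_+(X)$ which contains that metric.

*Proof of the Corollary.* Let $K$ be the group of orientation preserving isometries of the standard metric $g$, and put $Y=\operatorname{Diff}^+(X)/K$. The map $fK\mapsto f_*g$ to $\mathcal R_+(X)$ is equivariant, and $\iota_0\in K$. So both parts of (5.1) apply to $Y$.

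Let $\operatorname{Diff}_{[\omega]}$ be the group of diffeomorphisms preserving the class $[\omega]$, and put $K_\omega=K\cap\operatorname{Diff}_{[\omega]}$. This is $PU(3)$, respectively $(SO(3)\times SO(3))\rtimes\mathbb Z/2$. Every isometry of the intersection form is induced by an element of $K$. Hence
$$Y=\operatorname{Diff}_{[\omega]}/K_\omega .$$
For $\mathbb{CP}^2$, the exact homotopy sequence of this quotient gives the statement about $\pi_0$ and $\pi_1$ of the diffeomorphism group.

Let $\mathcal S$ be the space of symplectic forms in the class $[\omega]$. By Moser's argument, $f\mapsto f_*\omega$ is a Serre fibration from $\operatorname{Diff}_{[\omega]}$ onto a union of components of $\mathcal S$. Its fibre is $\operatorname{Symp}(X,\omega)$. By Gromov's theorem [Gr], the inclusion $K_\omega\subset\operatorname{Symp}(X,\omega)$ is a homotopy equivalence.

So $Y\to\mathcal S$ is a weak homotopy equivalence onto a union of components which contains $\omega$. The component of $\omega$ therefore has infinitely many nonzero homotopy groups. If $\mathcal S$ were simply connected, so would be $Y$, contrary to (5.1). ∎
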